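# Polynomial Diffeomorphisms of $\mathbf R^2$: Positive Metric Entropy for the Area-Preserving Hénon Map

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

Every quadratic diffeomorphism of the plane which preserves area and orientation and has nontrivial dynamics is affinely conjugate to one of the maps
$$f_a(x,y)=(y,\;y^2-a-x).$$
For $-1<a<3$ there is an elliptic fixed point, and these are the maps that Hénon [H] explored numerically in 1969. He saw closed invariant curves, and also scattered orbits which appear to fill a region of the plane. KAM theory accounts for the curves. It has remained unknown whether the chaotic orbits have positive area, even for one value of $a$.

Let $K_a\subset\mathbf R^2$ be the set of points with bounded orbit. We say that $f_a$ has *positive metric entropy* if $\lim\frac1n\log\|Df_a^n\|>0$ on a subset of $K_a$ of positive area. By Pesin's formula [P], this means that area on $K_a$ has positive entropy. Let $\mathcal U$ be the interior of the set of such parameters. Our main result is Theorem 9.2:

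*The open set $\mathcal U$ is dense in $(-1,3)$. Its closure also contains every parameter near which the topological entropy of $f_a|_{\mathbf R^2}$ is not constant.*

We also prove (Theorem 8.1): *Every real analytic family of area-preserving surface diffeomorphisms which generically unfolds a quadratic homoclinic tangency has positive metric entropy on an open set of parameters.*

Bedford, Lyubich and Smillie [BLS] combined Pesin theory with potential theory to study the measure of maximal entropy of a polynomial diffeomorphism of $\mathbf C^2$. That measure lies in $\mathbf R^2$ only when the real map has maximal entropy. For $a\in\mathcal U$ we obtain a hyperbolic measure which is real and absolutely continuous. By [P] it has an ergodic component of positive area which is Bernoulli up to a period, and by [BLS, Corollary 9.4] it is supported in $J^*$.

Near conservative homoclinic tangencies, Duarte [D] found wild hyperbolic sets, and Gorodetski [G] found transitive sets of Hausdorff dimension two. Berger and Turaev [BT] obtained positive metric entropy by $C^\infty$ perturbation. Their construction needs saddle connections, which polynomial diffeomorphisms do not have [U]. Recently, positive metric entropy was proved for the standard map of the torus at large parameters ([O]; see also [S]). That map expands strongly on almost all of a compact phase space. The Hénon family has no such regime, since almost every orbit escapes when $a$ is large.

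The paper has three parts.

In §§2–5 we construct an open set of disk maps with positive metric entropy. Two ideas come from [O]: cancellations between long expanding orbit segments are exponentially rare, and events at opposite ends of an expanding segment are nearly independent. The matching of scales and the counting of patterns in §3 follow [O]. Our model is designed so that its stable directions are rough while its unstable directions are almost constant. In place of the multiscale limit of [O] we use one quadratic inequality.

In §§6–7 we show that renormalizations of the maps $f_a$ enter this open set. Universality of this kind is known for generic maps in infinite-dimensional spaces ([T], [GST]). Here there is only one parameter, and we manufacture more: from $q$ independent tangencies of a reversible map we produce a family having $q+1$ of them.

In §§8–9 we find the Hénon family again, by renormalization, inside every subinterval of $(-1,3)$.

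We do not prove that $\mathcal U$ has full measure in $(-1,3)$, and we exhibit no explicit parameter. The sets of positive area that we find are very small.

Throughout, "area-preserving" includes orientation-preserving.

## §2. A Smooth Baker's Map

Let $Q=[0,1]^2$, $Q_\epsilon=[\epsilon,1-\epsilon]^2$ and $\rho(x,y)=(1-y,x)$. On each closed level curve of $x(1-x)y(1-y)$ in $Q$, the rotation $\rho$ is the Hamiltonian flow for a quarter period. Cutting off this time near $\partial Q$ gives an area-preserving diffeomorphism $\Phi$, supported in the interior of $Q$, with $\Phi=\rho$ on $Q_\epsilon$. Let $S_t$ be a Hamiltonian flow supported in the interior of $Q$, with $S_t(x,y)=(x-ty,y)$ on $Q_{2\epsilon}$ for $0\le t\le\epsilon/2$.

Let $\kappa$ be a large integer and $k=\kappa^4$. For $0\le i<k$ put $A_i(x,y)=(kx-i,y)$ and $t_i=\epsilon i/(2k)$. Let $G=A_i^{-1}\Phi^{-1}S_{t_i}A_i$ on $A_i^{-1}Q$, and let $G$ be the identity off $Q$. Let $T$ be a nontrivial integrable twist, supported in a thin annulus which surrounds $Q$ and encloses area less than $1+\epsilon$. Our model is $F_0=T\Phi G$.

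Taking unions over the $i$ with $\epsilon k\le i\le(1-\epsilon)k-1$, put
$$\mathcal A=\bigcup A_i^{-1}Q_{2\epsilon},\qquad \mathcal G=\bigcup A_i^{-1}Q_{4\epsilon}.$$
On the $i$th component of $\mathcal A$ we have
$$F_0(x,y)=\big(kx-i-t_iy,\ (y+i)/k\big).\tag{2.1}$$
Fix a large disk $D$. By Moser's twist theorem [M2], there is an $r\ge4$ with the following property. Every smooth area-preserving embedding $F:D\to\mathbf R^2$ which is $\eta$-close to $F_0$ in $C^r$, with $\eta$ small, has an invariant closed Jordan domain $\Omega$ of area at most $1+\epsilon$, with $Q\subset\Omega\subset[-1,2]^2$. Let $\mathbf P$ be normalized area on $\Omega$.

**Theorem 2.1.** *If $\epsilon$ is small, $\kappa\ge\kappa(\epsilon)$ and $\eta\le\eta(\epsilon,\kappa)$, then every such $F$ has a positive Lyapunov exponent on a set of $\mathbf P$-measure at least $1-C\epsilon$.*

In §§2–5 the constants $C,c,R,\delta,\alpha,n_0,n_1$ are absolute: they are fixed before $\epsilon$, $\kappa$ and $\eta$. The symbol $o(1)$ refers to $\kappa\to\infty$. Since $\eta$ is chosen last, we may replace $F$ by $F_0$ over a bounded number of steps with an error smaller than any prescribed power of $1/k$. We omit such errors.

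There is an $M=C(\epsilon)k$ with $\|D^pF^{\pm1}\|\le M^p$ near $\Omega$ for $1\le p\le4$. Write $z_t=F^tz$. The step between times $t$ and $t+1$ is *good* if $z_t\in\mathcal G$, and *bad* otherwise. A step is bad with probability at most $C\epsilon$.

For $i\le j$ let $b(i,j)$ be the number of bad steps in $[i,j]$, and put
$$g(i,j)=\log_M\|DF^{j-i}(z_i)\|,\qquad d(i,j)=j-i-g(i,j)+b(i,j)\ \ge0.$$
Since $\|A\|=\|A^{-1}\|$ in $SL_2$, the function $g$ extends to a pseudometric on $\mathbf Z$. By (2.1), $d(i,j)\le o(1)(j-i)$ when all steps in $[i,j]$ are good.

If $e$ is a most contracted unit vector of $A\in SL_2$, then for every unit vector $e'$
$$\|A\|\,|e\wedge e'|\le|Ae'|\le\|A\|\,|e\wedge e'|+\|A\|^{-1}.\tag{2.2}$$

**Lemma 2.2.** *Suppose that the step $[0,1]$ is good and that $g(0,j)\ge j/2$ for $1\le j\le n$. Then the most contracted direction of $DF^n(z)$ is within $o(1)$ of the vertical. The same holds in backward time, with the horizontal direction.*

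*Proof.* For $n=1$ use (2.1). By (2.2), the sine of the angle between the directions for $j$ and $j+1$ is at most $M^{1-g(0,j)-g(0,j+1)}\le M^{1/2-j}$. Now sum over $j\ge1$. $\square$

Let $(v,w)$ be a positive orthonormal basis and put $v_j=DF^jv$. Since area is preserved, there are numbers $s_j=s_j(z)$, with $s_0=0$, such that for all $s$
$$DF^j(w+sv)=v_j^\perp/|v_j|^2+(s-s_j)v_j.\tag{2.3}$$
Applying $DF$ gives
$$s_{j+1}-s_j=\Psi(z_j,v_j),\qquad \Psi(z,v)=-\frac{\langle DFv,DFv^\perp\rangle}{|v|^2|DFv|^2}.\tag{2.4}$$
The function $\Psi$ is homogeneous of degree $-2$ in $v$. For $|v|=1$ it is bounded by $M^2$, and its derivatives of order at most three are bounded by $k^C$. The same formulas hold for $F^{-1}$.

## §3. Cancellations

Let $X_n$ be the set of $z\in\Omega$ such that $b(-n,n)\le\delta n$ and some vector $u\ne0$ satisfies
$$|DF^{n}u|\le M^{-(1-\delta)n}|u|\quad\text{and}\quad|DF^{-n}u|\le M^{-(1-\delta)n}|u|.$$

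**Proposition 3.1.** *There are $\delta>0$ and $n_0$ such that $\mathbf P(X_n)\le\kappa^{-n/10}$ for $n\ge n_0$.*

For one of the two coordinate vectors $v$, we may write $u=w+sv$ with $|s|\le1$. We fix $v$, work on a line $z(\theta)=z_*+\theta v$, and put $u_j=DF^ju$. A time $j\in\mathbf Z$ is *hyperbolic* if $|v_j|\ge M^{0.9|j-i|}|v_i|$ for all $i$ between $0$ and $j$.

**Lemma 3.2.** *Let $j$ be hyperbolic at $\theta_0$, and put $\lambda=|v_j(\theta_0)|$. For $|\theta-\theta_0|\le k^{-C}/\lambda$ we have*
$$|\partial_\theta^pv_j|\le k^C\lambda^{p+1}\quad(1\le p\le3),\qquad|\partial_\theta^3s_j|\le k^C\lambda.$$

*Proof.* Say $j>0$. Parametrize $\gamma_i=F^iz(\theta)$ by $\lambda\theta$, and put $h=j-i$. At $\theta_0$ we have $M^{-h}\le|\gamma_i'|\le M^{-0.9h}$. Consider an interval on which these bounds hold up to a factor 2.

In the chain rule for $\gamma_{i+1}^{(p)}$, the term $\gamma_i^{(p)}$ is multiplied by at most $M$. The other terms are products of lower derivatives of total order $p$. Since $0.9p>1$, induction on $p$ gives
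$$|\gamma_i^{(p)}|\le k^CM^{-0.9ph},\qquad p=2,3,4.$$
The case $p=2$ shows that the bounds on $\gamma_i'$ persist on an interval of the stated length. Finally, by (2.4), $\lambda^2s_j=\sum_{i<j}\Psi(\gamma_i,\gamma_i')$. The third derivative of the $i$th term is at most $k^CM^{2h}M^{-2.4h}$, which is summable. $\square$

Fix an integer $R\ge C+10$, with $C$ as in Lemma 3.2. Reading steps away from time $0$, call a step *perfect* if it is good, multiplies $|v_j|$ by at least $M^{0.9}$, and does not increase $|u_j|$. A time $j>0$ is *admissible* if it is hyperbolic and all steps in $[j-1,j+2R+1]$ are perfect. Negative times are treated symmetrically. A triple $(m,j,j')$ is *admissible* if $j>0>j'$ are admissible and
$$\kappa^{-3}\le k^R\kappa^{-m}|v_j|<\kappa^{-2},\qquad|v_j|\le|v_{j'}|\le M|v_j|.$$

**Lemma 3.3.** *Let $I$ be a $\kappa$-adic interval of length $\ell=\kappa^{-m}$. Let $E\subset I$ be the set where $(m,j,j')$ is admissible for some $u$. Then $E$ meets at most a fraction $26/\kappa$ of the $\kappa$-adic subintervals of length $\kappa^{-6}\ell$.*

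*Proof.* Fix $\theta_0\in E$ and put $\lambda=|v_j(\theta_0)|$. Lemma 3.2 applies on $I$ at both times $j$ and $j'$. The vector $v_j$ is nearly horizontal, and $v_{j'}$ is nearly vertical.

Let $e$ be a constant vector uniformly transverse to $v_j$, and define $\tilde s(\theta)$ by $DF^j(w+\tilde sv)\parallel e$. If $u_j\parallel e^*$, then
$$s-\tilde s=\frac{e^*\wedge e}{(v_j\wedge e)(v_j\wedge e^*)}.\tag{3.1}$$
By (2.3), $\tilde s-s_j$ is a smooth function of $v_j$, homogeneous of degree $-2$. By Lemma 3.2, $\tilde s$ therefore differs on $I$ from a quadratic polynomial by $O(k^{-8}\ell^2)$. The same holds at time $j'$.

*The past.* Take $e=(1,0)$. A good backward step which does not lengthen a vector forces $|dy/dx|\le1$ for that vector. Returning through $2R$ good steps, we see that $u_{j'}$ has slope at most $k^{-3R}$. Hence on $E$
$$s=P^-(\theta)+O(k^{-8}\ell^2+k^{-3R}\lambda^{-2}),$$
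with $P^-$ quadratic.

*The future.* For $0\le h<R$, the curve $F^{j+h}z(I)$ has length at most $2\kappa^{-2}/k$. It therefore lies in one component of $\mathcal A$, say with index $i_h$. Take $e=(\sigma,1)$, where $\sigma=\sum_{h<R}t_{i_h}k^{-2h-1}$. For $\theta\in E$, let $i(\theta)$ be the index of the component containing $z_{j+R}$.

The vector $u_{j+2R}$ has $|dx/dy|\le1$. Pulling it back by (2.1), we find that $u_j$ has
$$dx/dy=\sigma+\tfrac\epsilon2k^{-2R-2}\big(i(\theta)+\zeta\big),\qquad|\zeta|\le2/k.$$
Put $\Lambda=\frac\epsilon2k^{-2R-2}(v_j(\theta_0)\wedge e)^{-2}$, so that $\Lambda\ge k^{-2}\ell^2$. The denominator of (3.1) is constant up to a relative error $O(k^{-8})$. Equating the two expressions for $s$ and dividing by $\Lambda$, we obtain a quadratic polynomial $P$ with
$$|P(\theta)-i(\theta)|\le3/k\quad\text{on }E.$$

By Lemma 3.2, $k$ times the abscissa of $z_{j+R}$ is within 1 of an affine function $\tau$ of $\theta$. Use $\tau$ as the coordinate on $I$. Then $I$ has length $L\in[\kappa/2,2\kappa^2]$, and $|i-\tau|\le2$ on $E$.

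On the interval where $P'<1/2$, the inequality $|P-\tau|\le3$ confines $E$ to an interval of length 12. On the interval where $P'\ge1/2$, each of the at most $L+5$ values of $i$ contributes an interval of length at most $12/k$. The subintervals in the statement have length at most $2/k$, so those which meet $E$ have total length at most 13. $\square$

*Proof of Proposition 3.1.* Let $z(\theta)\in X_n$. Since $v_j\wedge u_j=1$, we have $\log_M|v_{\pm n}|\ge(1-\delta)n-1$. Each step changes $\log_M|v_j|$ and $\log_M|u_j|$ by at most 1. Thus on each side of 0 there are at most $12(\delta n+1)$ imperfect steps.

The non-hyperbolic times can be covered greedily by disjoint intervals on which $\log_M|v_j|$ grows at a rate less than $0.9$. So they number at most $10(\delta n+1)$ on each side. For small $\delta$ and $n\ge n_0$, at most $n/100$ times on each side are inadmissible.

To each admissible $j\in[1,n/2]$ assign the first negative time $j'$ with $|v_{j'}|\ge|v_j|$. The values $|v_j|$ are separated by factors of at least $M^{0.9}$, so each $j'$ is used at most twice. Hence at least $n/3$ of these $j$ belong to admissible triples. Keeping every second one, we get $\lceil n/6\rceil$ triples in which $j$ and $j'$ are strictly monotone and the numbers $m\in[0,3n]$ have gaps of at least 6.

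There are at most $2^{5n+1}$ such patterns. By Lemma 3.3, each occurs on a set of length at most $3(26/\kappa)^{n/6}$. Fubini's theorem completes the proof. $\square$

## §4. Product Structure

Fix $\alpha=\min(1/100,\delta/50)$, and put
$$\tau^+=\min\{n\ge1:d(0,n)>\alpha n\},\qquad\tau^-=\min\{n\ge1:d(-n,0)>\alpha n\}.$$
Let $p_N$ be the probability that $d(0,n)>\alpha n/4$ or $d(-n,0)>\alpha n/4$ for some $1\le n\le N$.

**Proposition 4.1.** $\ \mathbf P(\tau^+\le N\text{ and }\tau^-\le N)\le C(\epsilon+p_N^2)$.

*Proof.* Let $n_1$ be a large constant. From the event we remove:

* the points outside $Q_{4\epsilon}$;
* the points with a bad step in $[-n_1,n_1]$;
* the points with $b(0,n)>\alpha n/2$ or $b(-n,0)>\alpha n/2$ for some $n$.

By the maximal ergodic inequality this costs at most $C\epsilon$. Call the remaining set $Z$.

*A field of stable directions.* Take $v=(1,0)$. Let $\chi$ be a smooth cutoff which is 0 on $[0,1]$ and 1 on $[2,\infty)$. On the open set where $z_0,\dots,z_{n_1-1}\in\operatorname{int}\mathcal A$, put
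$$\sigma=s_{n_1}+\sum_{j\ge n_1}\chi(M^{-0.97j}|v_j|)\,\Psi(z_j,v_j).$$
The $j$th term is at most $M^{2-1.94j}$. Since $|Dv_j|\le M^{2j+1}$, its gradient is at most $M^{C-0.91j}$. For $F_0$ the function $s_{n_1}$ is locally constant. Thus $\sigma$ is $C^1$, $\sigma=o(1)$, and $|D\sigma|\le1/2$.

Let $z\in Z$, and consider the straight segment through $z$, over $4\epsilon\le y\le1-4\epsilon$, whose slope $dx/dy$ is the model value of $s_{n_1}$. By (2.1), its first $n_1$ iterates stay in $\bigcup A_i^{-1}Q_{3\epsilon}$. The solution $\Gamma_z$ of $dx/dy=\sigma$ through $z$ stays within $M^{3-1.94n_1}$ of this segment. It is therefore defined over the same range of $y$.

*Distortion.* Let $n=\tau^+(z)$, so that $n>n_1$. By Lemma 2.2, $|v_j(z)|\ge M^{0.99j-3}$ for $j\le n$. We claim that, for every $j\le n$, the value of $|v_j|$ on $\Gamma_z$ stays within a factor 2 of its value at $z$.

By continuity we may assume this with a factor 3. Then $|v_j|\ge2M^{0.97j}$ for $n_1\le j\le n$, so the corresponding cutoffs equal 1. For $n_1\le j\le l\le n$, formula (2.3) gives
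$$|DF^j(w+sv)|\le M^{3-0.94j}\quad\text{for }s=\sigma\text{ and for }s=s_l.$$
The case $s=\sigma$ bounds $z_j'=dz_j/dy$. In the case $s=s_l$, we expand a vector in the unimodular basis $v_j$, $DF^j(w+s_lv)$, and get
$$\|DF^{l-j}(z_j)\|\le M^{3-0.94j}|v_l|+|v_j|/|v_l|\le2M^{3-0.94j}|v_l|.$$
Now
$$v_l'=\sum_{j<l}DF^{l-j-1}(z_{j+1})\,D^2F(z_j)(z_j',v_j).$$
A term with $j\ge n_1$ is at most $2M^{8-0.88j}|v_l|$. The terms with $j<n_1$ are negligible compared with $|v_l|$, because $F_0$ is affine on $\mathcal A$. Hence $|v_l'|\le|v_l|/10$ for all $l\le n$, which proves the claim.

At $z$ we have $n-g(0,n)>\alpha n/2$. On $\Gamma_z$, formula (2.3) gives $\|DF^n\|\le2|v_n|\le4\|DF^n(z)\|$. Thus $d(0,n)>\alpha n/4$ on all of $\Gamma_z$.

*The product.* Let $\xi(z)$ be the abscissa of $\Gamma_z$ at $y=1/2$. By Gronwall's inequality, the union of the curves $\Gamma_z$ has area at least $|\xi(Z)|/2$. So $|\xi(Z)|\le3p_N$.

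The same construction for $F^{-1}$, with $v=(0,1)$, gives nearly horizontal curves and a function $\xi^-$ with $|\xi^-(Z)|\le3p_N$. Two curves from different families meet at most once. Thus $(\xi,\xi^-)$ is injective on $Z$. It is $C^1$ near $Z$, with Jacobian at least $1/4$. It follows that $Z$ has area at most $36p_N^2$. $\square$

## §5. Positive Exponents

Call an interval $[i,j]$, $i<j$, *slow* if $d(i,j)\ge(j-i)/2$. Let $Y_N$ be the union of the sets
$$\Omega\setminus\mathcal G,\qquad\{\tau^+\le N,\ \tau^-\le N\},\qquad F^tX_n\quad(n\ge n_0,\ |t|\le5n).$$
By Propositions 3.1 and 4.1, $\mathbf P(Y_N)\le C(\epsilon+p_N^2)$.

**Lemma 5.1.** *If $[i,j]$ is slow and has length $m\le N+1$, then $z_t\in Y_N$ for at least $cm$ times $t\in[i,j)$.*

*Proof.* A slow interval contains a bad step, so we may assume that $m$ exceeds a large constant. We may also assume that fewer than $\alpha m$ of its times have both $\tau^\pm\le N$.

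Let $t^+$ be the first time in $(i,j)$ with $\tau^+>N$, or $j$ if there is none. Let $t$ be the last time in $(i,t^+)$ with $\tau^->N$, or $i$ if there is none. Then $t^+-t\le\alpha m+1$, and so
$$d(i,t)\le\alpha m,\qquad d(t,j)\le d(t^+,j)+3(t^+-t)\le5\alpha m.$$
Put
$$\Delta=g(i,t)+g(t,j)-g(i,j)=d(i,j)-d(i,t)-d(t,j),\qquad n=\lfloor\Delta/2\rfloor.$$
Then $n\ge m/5\ge n_0$, and $n\le\min(t-i,j-t)$ by the triangle inequality. In particular, $d(i,t)$ and $d(t,j)$ are at most $\delta n/2$.

Let $e^-$ and $e^+$ be most contracted unit vectors of $DF^{i-t}(z_t)$ and $DF^{j-t}(z_t)$. Applying $DF^{j-i}(z_i)$ to $DF^{i-t}e^-$ and using (2.2), we get $|e^-\wedge e^+|\le M^{-\Delta}$. Consequently
$$|DF^{-n}e^-|\le M^{-n+d(i,t)},\qquad|DF^ne^-|\le M^{-n+d(t,j)}+M^{n-\Delta}.$$
Thus $z_t\in X_n$, and the orbit lies in $Y_N$ at every time in $[i,j]$. $\square$

**Lemma 5.2.** *For $n\le N+1$,*
$$d(0,n)\le o(1)n+C\,\#\{0\le t<n:z_t\in Y_N\}.$$

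*Proof.* Let $U$ be the set of steps lying in slow subintervals of $[0,n]$. It contains all bad steps. Call $t\in(0,n)$ a *cut* if neither adjacent step is in $U$. By Lemma 2.2 and (2.2), a cut satisfies
$$g(i,j)\ge g(i,t)+g(t,j)-\log_M2\qquad(0\le i<t<j\le n).$$
Split $[0,n]$ at all cuts. At least $n-3|U|$ of the pieces are single good steps, so $d(0,n)\le4|U|+o(1)n$. Finally, cover $U$ by slow intervals with overlap at most two, and apply Lemma 5.1. $\square$

*Proof of Theorem 2.1.* Apply Lemma 5.2 to $[0,n]$ and to $[-n,0]$. The maximal ergodic inequality gives $p_{N+1}\le C\,\mathbf P(Y_N)$. Hence
$$p_{N+1}\le C_1(\epsilon+p_N^2),\qquad p_0=0,$$
with $C_1$ absolute. If $4C_1^2\epsilon\le1$, induction gives $p_N\le2C_1\epsilon$ for all $N$. Outside a set of measure $2C_1\epsilon$ we therefore have $\|DF^n\|\ge M^{(1-\alpha/4)n}$ for all $n\ge1$. $\square$

## §6. Independent Tangencies

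We now fix $F_0$ and release the other notation of §§2–5. A *chain* of period $p$ is a recurrence
$$\beta_ix_{i+1}+\beta_{i-1}x_{i-1}=x_i^2-a_i,\tag{6.1}$$
with real $p$-periodic coefficients and $\beta_i\ne0$. We identify it with the area-preserving map $(x_0,x_1)\mapsto(x_p,x_{p+1})$. Let $\mathcal H_p$ be the family of all chains of period $p$. A chain is *symmetric* if $a_{1-i}=a_i$ and $\beta_{-i}=\beta_i$. In this case the mirror $i\mapsto1-i$ takes solutions to solutions.

When all coefficients are positive, the substitution $x_i=\sqrt{a_i}\,y_i$ gives
$$y_i^2=1+u_iy_{i+1}+v_iy_{i-1},\qquad u_i=\frac{\beta_i\sqrt{a_{i+1}}}{a_i},\quad v_i=\frac{\beta_{i-1}\sqrt{a_{i-1}}}{a_i}.\tag{6.2}$$
For symmetric chains of period $2m$, scaled so that $a_0=a_1=1$, we have $u_{1-i}=v_i$, and $u_1,v_1,\dots,u_m,v_m$ are free coordinates. Let $\mathcal S_m$ be the box in which they all lie in $(0,0.45)$. Let $\mathcal S_0\subset\mathcal S_1$ be the segment $u_i=v_i=t$. Up to scaling, it consists of the maps $f_a^2$ with $a=t^{-2}$.

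We code solutions as in the anti-integrable limit [AA]. A *word* is a sequence of signs $s_i$ on an interval of $\mathbf Z$ in which every sign has a neighbor equal to $+$. At the site beyond each finite end we prescribe a boundary value in $[-1,1]$. The map
$$(y_i)\mapsto\big(s_i\sqrt{1+u_iy_{i+1}+v_iy_{i-1}}\,\big)$$
preserves the set $0.55\le s_iy_i\le1.55$ and contracts it by the factor $0.82$. So each word determines a solution.

This solution is holomorphic in the parameters and boundary values, on a complex neighborhood independent of the word. The contraction also gives *locality*: a change of the word or of the boundary values at distance $n$ from a site changes the solution there by $O(\theta^n)$. Here and below $\theta<1$, and estimates hold on complex neighborhoods, so they may be differentiated.

Suppose that two solutions $y,\tilde y$ agree at site 0 and have the same signs at sites $1,\dots,N-1$. Subtracting their equations gives
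$$\tilde y_1-y_1=\Pi\cdot(\tilde y_N-y_N),\qquad\Pi=\prod_{i=1}^{N-1}\frac{u_i}{\rho_i},\tag{6.3}$$
where
$$\rho_1=y_1+\tilde y_1,\qquad\rho_i=y_i+\tilde y_i-v_iu_{i-1}/\rho_{i-1}.$$
This recursion is a contraction on $|\rho|\ge0.8$. Thus $\rho_i$ has the sign $s_i$ and also satisfies locality. It follows that $\Pi$ has the sign $\prod s_i$, and that $\log|\Pi|$ has derivatives $O(1)$ in the boundary values and $O(N)$ in the parameters.

We use finite *blocks* of a common length $L$, divisible by the period, which begin and end with $++$:

* $w_\emptyset$ has no minus sign;
* $w_j$, for $1\le j\le\max(m,1)$, has one minus sign, at a site $\equiv j$;
* $w_{01}$ has two adjacent minus signs, at sites $\equiv0,1$.

For a block $w$, let $\mu(w)$ be the product of $\rho_i/u_i$ over one block of the periodic solution with word $w^\infty$. This is the unstable multiplier of that solution. Put $\chi(w)=\log|\mu(w)|>0$, and note that $\mu(w_1)<0$. Locality, applied on each side of the middle of a run of blocks, gives:

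$(*)$ *Adding one block to a run of $n$ blocks $w$ multiplies $\Pi$ by $\mu(w)^{-1}(1+O(\theta^n))$.*

**Lemma 6.1.** *Outside a proper analytic subset of $\mathcal S_m$, the ratios $\chi(w)/\chi(w_1)$ have rank at least $m+1$. The ratio $\chi(w_\emptyset)/\chi(w_1)$ is not constant.*

*Proof.* Expand $\sum\log|\rho_i|$ for $u,v=O(t)$, using $y_i=s_i\big(1+\frac12u_is_{i+1}+\frac12v_is_{i-1}\big)+O(t^2)$. The coefficient of $s_j$ is $\frac12(u_{j-1}+v_{j+1})$ to first order. The coefficient of $s_0s_1$ is $\frac14(u_{-1}u_0+u_0v_1+v_1v_2)$ to second order. Hence
$$\chi(w_j)-\chi(w_\emptyset)=-(u_{j-1}+v_{j+1})+O(t^2),$$
$$\chi(w_{01})-2\chi(w_1)+\chi(w_\emptyset)=v_1^2+2v_1v_2+O(t^3).$$
For $m\ge1$, the $m$ linear forms involve disjoint pairs of coordinates, and the first is $-(v_1+v_2)$. So the $m+1$ leading terms are independent.

Divide these expressions by $\chi(w_\emptyset)$, put $(u,v)=t(u',v')$, and let $t\to0$. Since $\chi(w_\emptyset)/(L|\log t|)\to1$ in $C^1$, the rank is at least $m+1$ somewhere. Analyticity gives the first assertion. The formula for $j=1$ gives the second assertion and the case $m=0$. $\square$

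Consider two half-infinite words, one on each side of site 0. Their solutions give functions $y_{\pm1}=\varphi^\pm(y_0)$. Put
$$W(y)=y^2-1-u_0\varphi^+(y)-v_0\varphi^-(y).$$
A double zero of $W$ is a tangency between a stable and an unstable manifold.

**Lemma 6.2.** *For the pair $\cdots++-\,\bullet\,-++\cdots$ and $u_i=v_i=t\le0.45$, the function $W$ has a unique critical point in $(-1,1)$, and $W''>1$. The critical value changes sign at some $t_*\in(0.3,0.45)$.*

*Proof.* We have $y_i\ge1$ for $i\ge3$, and hence $y_2\ge0.86$ and $|y_1|\ge0.86$. Differentiating (6.2) once and twice in $y_0$ gives $\sup|y_i'|\le0.36$ and $\sup|y_i''|\le0.32$ over $i\ge1$. This proves the first assertion. For $t=0.3$ we have $W(0)\le-1+0.93<0$. For $t=0.45$ we have
$$W\ge y^2-1+0.9\sqrt{1.38+0.45y}\ge y^2-0.18|y|+0.04>0.\qquad\square$$

From now on we work near the parameter $t_*$ in $\mathcal S_m$. A *fold* is a pair of half-words which agrees with the pair above up to a large distance and then continues with blocks. Its function $W$ has a nondegenerate minimum, whose value we call $\Delta$.

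Suppose that a half-word ends in $w^\infty$. To *break it at $n$* is to keep $n$ of these blocks and continue with copies of a different fixed block. By (6.3) and $(*)$, this changes $\Delta$ by
$$\mu(w)^{-n}(C+o(1)),\tag{6.4}$$
where $C$ is a nonvanishing function of the parameters. If both sides are broken, the two changes add.

**Proposition 6.3.** *For every $\tau>0$ there are a parameter $\lambda_*\in\mathcal S_m$ and $m+1$ folds whose values $\Delta_l$ vanish at $\lambda_*$ with independent differentials, and such that $\chi(w_\emptyset)\mathbf Z+\chi(w_1)\mathbf Z$ is $\tau$-dense in $\mathbf R$.*

*Proof.* Choose a segment of parameters on which the $\Delta$ of Lemma 6.2 changes sign, at $t=t_0$ say. We may arrange that $\chi(w_\emptyset)/\chi(w_1)$ is nonconstant on it, and that it is not contained in the exceptional set of Lemma 6.1.

Break one side at $n$. By (6.4), the new value has a zero $t_n\ne t_0$ exponentially close to $t_0$. This zero is simple, because
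$$|\Delta'(t_n)|\asymp|\Delta(t_n)|/|t_n-t_0|\gg n|\Delta(t_n)|.$$
For large $n$ the point $t_n$ is not exceptional. The values of $\chi(w_\emptyset)/\chi(w_1)$ at $t_n$ converge without being equal to their limit, so they are irrational or have large denominators. This gives one fold, together with the density and rank conditions. Both conditions are open.

Suppose we have $j\le m$ folds at a parameter $\lambda$, and let $Z=\{\Delta_1=\dots=\Delta_j=0\}$. By the rank condition, some ratio $\chi(w)/\chi(w_1)$ has nonzero differential along $Z$ at $\lambda$. Change the $j$th fold far from site 0, so that its sides end in $w^\infty$ and $w_1^\infty$. This moves $Z$ and $\lambda$ arbitrarily little in $C^1$.

Now break these sides at $n$ and $n'$ to form an additional fold. On $Z$ its value is
$$\mu(w)^{-n}(C+o(1))+\mu(w_1)^{-n'}(C'+o(1)).$$
Choose the parity of $n'$ so that the two terms have opposite signs. The value then vanishes exactly when
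$$\chi(w)-\tfrac{n'}n\chi(w_1)=\tfrac1n\log\Big|\frac{C+o(1)}{C'+o(1)}\Big|.$$
Let $n\to\infty$, with $n'/n$ tending to the value of $\chi(w)/\chi(w_1)$ at $\lambda$. The limiting equation has a regular zero on $Z$ at $\lambda$. So we get $j+1$ independent folds at a nearby parameter. $\square$

*Remark.* Ratios of exponents are a classical source of secondary tangencies; see for instance [Ta].

## §7. Renormalization

Let $\mathcal F$ be a family of area-preserving maps. An area-preserving diffeomorphism $g$ of $\mathbf R^2$ is a *limit* of $\mathcal F$ if
$$\psi_n^{-1}f_n^{N_n}\psi_n\to g\quad\text{in }C^\infty\text{ on compact sets},$$
for some $f_n\in\mathcal F$, some $N_n\ge1$, and some embeddings $\psi_n$ with constant Jacobian, defined on disks which exhaust $\mathbf R^2$. Write $\mathcal L(\mathcal F)$ for the set of limits. A diagonal argument gives $\mathcal L(\mathcal L(\mathcal F))=\mathcal L(\mathcal F)$.

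**Proposition 7.1.** *The set $\mathcal L(\mathcal S_m)$ contains $\mathcal H_{m+1}$ and $\mathcal S_{m+1}$.*

*Proof.* Put $q=m+1$. Take $\lambda_*$ and folds $T_1,\dots,T_q$ from Proposition 6.3, indexed cyclically. Fix a target chain $(a_l,\beta_l)\in\mathcal H_q$.

Join $T_l$ to $T_{l+1}$ by a finite word, which we call a *passage*. It consists of $n$ blocks' length of the right side of $T_l$, runs of at least $n$ blocks $w_\emptyset$ and $w_1$, and $n$ blocks' length of the left side of $T_{l+1}$. We insert a few plus signs to keep all positions correct modulo the period.

Let $z_l$ be the value of $y$ at the center of $T_l$. The $l$th passage has boundary values $z_l$ and $z_{l+1}$. The equations which remain to be solved are
$$z_l^2-1-P_l(z_l,z_{l+1})-P'_{l-1}(z_{l-1},z_l)=0,\tag{7.1}$$
where $P_l$ and $P_l'$ are the terms $uy$ and $vy$ contributed by the two ends of the passage. The Wronskian of the linearization of (6.1) is constant, and $x=y$ at the centers. Hence
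$$\partial P_l/\partial z_{l+1}=\partial P_l'/\partial z_l=:e_l.$$
By (6.3), $e_l=u\,\Pi$.

By locality, the left side of (7.1) is $W_l(z_l)+O(\theta^n)$. The implicit function theorem gives a point $(c_l)$, depending on the parameter, at which the $l$th left side has zero derivative in $z_l$ for every $l$. Its value there is $\tilde\Delta_l=\Delta_l+O(\theta^n)$.

Define $\gamma_l>0$ by $\gamma_l^3W_l''=2$, evaluated at the minimum of $W_l$ for $\lambda_*$. Put $h=e^{-An}$, with $A$ a large constant. By $(*)$ and $\tau$-density, we can add $O(n)$ blocks to the runs so that $e_l\gamma_l\gamma_{l+1}/h$ is within a factor $e^{5\tau}$ of $\beta_l$. The sign is set by the parity of the number of blocks $w_1$. Pass to a subsequence along which these numbers converge, say to $\beta_l'$.

Since the $\Delta_l$ are independent, we can solve $\tilde\Delta_l=-a_lh^2/\gamma_l$ by an exponentially small change of parameter. The passages have length $O(n)$, so this changes $e_l$ by a factor $1+o(1)$. Put $z_l=c_l+h\gamma_lX_l$ and multiply (7.1) by $\gamma_l/h^2$. It becomes
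$$X_l^2-a_l-\beta_l'X_{l+1}-\beta'_{l-1}X_{l-1}=o(1),$$
uniformly on compact complex sets.

To interpret this as a limit, let $y^+$ be the value of the solution at the site following $z_1$. Use the coordinates $X_1$ and
$$\big(uy^+-P_1(z_1,c_2)\big)\big/\big(e_1(c_1,c_2)\,h\gamma_2\big)=X_2+o(1).$$
This chart has constant Jacobian. In it, an iterate of our map converges to the chain $(a_l,\beta_l')$. Letting $\tau\to0$ gives $\mathcal H_q\subset\mathcal L(\mathcal S_m)$.

For $\mathcal S_q$ we use the cycle $T_1,\dots,T_q,\bar T_q,\dots,\bar T_1$, where bars denote mirror images. We choose the passages in mirror pairs. The two exceptions, from $T_q$ to $\bar T_q$ and from $\bar T_1$ to $T_1$, are taken to be their own mirror images, and blocks are added to them symmetrically. These two contain an even number of minus signs, so their $e_l$ are positive, as the target requires.

By uniqueness, the $c_l$ and the $\tilde\Delta_l$ are symmetric. Thus the $2q$ conditions on the $\tilde\Delta_l$ reduce to $q$ conditions, which can be solved as before. The same limit gives every symmetric chain of period $2q$ with positive $\beta_l$. $\square$

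**Theorem 7.2.** *Every smooth area-preserving diffeomorphism of $\mathbf R^2$ is a limit of the Hénon family.*

*Proof.* By Proposition 7.1 and induction, all chains are limits of the Hénon family. Let $\Gamma$ be the group generated by the area-preserving affine maps and $S(x,y)=(x,y+x^2)$.

Each element of $\Gamma$ is affinely conjugate to a product of maps $AS$ with $A$ affine. After a small perturbation, no $A$ preserves the vertical direction. Then $(x',y')=AS(x,y)$ can be written
$$y=\beta x'-x^2+\ell(x),\qquad y'=-\beta x+\ell'(x'),$$
with $\ell,\ell'$ affine. Eliminating the $y$'s and translating the $x$'s gives a chain. So $\Gamma$ consists of limits.

It remains to see that $\Gamma$ is dense; compare [AL] and [T]. Consider the polynomials $H$ for which $\Gamma$ contains an analytic curve $G_t=\mathrm{id}+t^jX_H+O(t^{j+1})$, for some $j\ge1$. Reparametrization, composition, inversion and commutators show that they form a Lie algebra. This algebra is invariant under $SL_2$, and it contains $x^3$ and all polynomials of degree at most two. Hence it contains all cubics. Since $\{x^n,x^2y\}=nx^{n+1}$, it contains all polynomials.

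Now $(G_{(s/N)^{1/j}})^N$ converges in $C^\infty$ to the time-$s$ map of $X_H$, on compact sets where that map is defined. Finally, an area-preserving $g$ with $g(0)=0$ is joined to a linear map by the isotopy $g(tz)/t$. On a large disk, we approximate the Hamiltonian of this isotopy by one which is polynomial and piecewise constant in time. $\square$

**Corollary 7.3.** *Suppose that all the maps $f_a$ are limits of a smooth family $\mathcal F$. Then, for a nonempty open set of parameters of $\mathcal F$, the Lyapunov exponent is positive on a set of bounded orbits of positive area.*

*Proof.* By Theorem 7.2, some $\psi^{-1}f^N\psi$ with $f\in\mathcal F$ is $\eta$-close to $F_0$ in $C^r(D)$. This is an open condition on $f$, and Theorem 2.1 applies. $\square$

In particular, $\mathcal U$ is not empty.

## §8. Homoclinic Tangencies

Let $p$ be a saddle of a real analytic area-preserving family with parameter $a$. Passing to an iterate, we assume that $p$ is fixed and has multiplier $\mu>1$. By Moser's normal form [M1], whose proof is uniform in analytic parameters, there are analytic area-preserving coordinates in which the map is
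$$(\xi,\eta)\mapsto\big(\xi N(\xi\eta),\ \eta/N(\xi\eta)\big),\qquad N(0)=\mu.$$
A homoclinic orbit at $a_0$ gives an iterate $G=(G_1,G_2)$ which takes a point $(\xi_0,0)$ to a point $(0,\eta_0)$. Put $W(\xi,a)=G_1(\xi,0,a)$. The *order* of the intersection is the order of the zero of $W(\cdot,a_0)$ at $\xi_0$. We call a tangency *generic* if $\partial_aW\ne0$ there.

At a generic tangency of even order $d$, put $x=\xi-\xi_0$, and let $t$ be a suitable multiple of $a-a_0$. Then, with $bc\ne0$,
$$G_1=t+b\eta+cx^d+x(b_1t+b_2\eta)+O\big(|x|^{d+1}+x^2(|t|+|\eta|)+t^2+\eta^2\big),$$
$$G_2=\eta_0-x/b+O(x^2+|t|+|\eta|).$$

We use the classical rescaling (cf. [GST]). Follow $G$ by $n$ steps near $p$. Choose $t_n,\eta_n=O(\mu^{-n})$ so that this return map fixes $(\xi_0,\eta_n)$ when $t=t_n$. Put
$$h=\mu^{-n/(d-1)},\qquad x=hX,\qquad\eta=\eta_n+\mu^{-n}hY,\qquad t=t_n+\mu^{-n}hA.$$
For bounded $X,Y,A$, the factor $N^n$ equals $\mu^n(1+o(1))$ and has relative variation $o(h)$. Along a subsequence, the return maps therefore converge to
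$$(X,Y)\mapsto(A+bY+cX^d+b_3X,\ -X/b),\qquad A\in\mathbf R,\tag{8.1}$$
where $b_3=0$ if $b_1=b_2=0$. For $d=2$ this is the Hénon family, up to affine conjugacy. Corollary 7.3 now gives:

**Theorem 8.1.** *Suppose that a real analytic family of area-preserving surface diffeomorphisms has a generic quadratic homoclinic tangency at $a_0$. Then $a_0$ is in the closure of an open set of parameters with positive metric entropy.*

Call a saddle *two-sided* if each of its four branches contains a transverse homoclinic point. Then $W^s(p)$ contains graphs
$$\xi=\Sigma_n(\eta,a)=\mu^{-n}(\xi_1+o(1)),$$
with $\xi_1\ne0$ of either sign, and $W^u(p)$ contains the analogous graphs over the $\xi$-axis.

**Lemma 8.2.** *For a two-sided saddle, Theorem 8.1 holds for generic tangencies of every even order $d$.*

*Proof.* Let $d\ge4$. Suppose first that $b_1\ne0$. Compare the unstable curve with the graph $\Sigma_n$, whose height is $e=\mu^{-n}\xi_1$, for $t$ between $e/2$ and $2e$. The difference has a critical point with $|x|\asymp|e|^{1/(d-1)}$. Its second derivative there has size $|x|^{d-2}\gg|e|$, and its value is $t-e+o(e)$. This gives generic quadratic tangencies arbitrarily close to $a_0$. If $b_1=0$ and $b_2\ne0$, the same argument applies to an unstable graph of height $e$, with $t$ near $-be$.

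If $b_1=b_2=0$, then by (8.1) the recurrences $y_i^d=1+t(y_{i+1}+y_{i-1})$, $t>0$, are limits of our family. It suffices to find a generic quadratic tangency among them.

For $t\le0.55$, solve the half-word $-++\cdots$ by contraction on $0.9\le s_iy_i\le1.25$. We have $|y_i|^d\ge0.8$, and so $d|y_i|^{d-1}\ge0.8d$. Differentiating the recurrence gives, for $i\ge1$,
$$|y_i'|\le0.84/d,\qquad|y_i''|\le0.3,\qquad|\partial_ty_i|\le1.2.$$
For $\varphi=y_1$, the equation at site 1 then gives $\varphi'\ne0$ and $|\varphi''|\le1.4|\varphi'|$.

Let $W=y^d-1-2t\varphi(y)$. At any critical point in $(-1,1)$ we have $dy^{d-1}=2t\varphi'$, and hence
$$W''=2t\big((d-1)\varphi'/y-\varphi''\big)>0.$$
Since $W'(-1)<0<W'(1)$, there is a unique critical point, which is a nondegenerate minimum. Its value is negative for $t=0.3$ and positive for $t=0.55$. Also $\partial_tW=-2\varphi-2t\,\partial_t\varphi>0$. This is the required tangency. $\square$

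We return to the maps $f_a$. The next lemma is a form of Ushiki's theorem [U].

**Lemma 8.3.** *If $p$ and $q$ are saddles of $f_a$, then $W^u(p)$ and $W^s(q)$ have no arc in common.*

*Proof.* Let $\psi^u,\psi^s:\mathbf C\to\mathbf C^2$ be the injective parametrizations of the complex manifolds. Let $V$ be the open set of points near which $\psi^u=\psi^s\circ h$ with $h$ holomorphic, and suppose that $V\ne\emptyset$.

By the identity theorem, $h\to\infty$ at every point of $\partial V$. By Radó's theorem applied to $1/h$, such a point is isolated in $\mathbf C\setminus V$. Thus $V$ is dense. Then $\psi^u$ takes its values in the compact set of bounded complex orbits, contradicting Liouville's theorem. $\square$

**Proposition 8.4.** *Let $I$ be an open interval disjoint from $\mathcal U$. Consider a homoclinic point of a two-sided saddle at $a_0\in I$. For all $a$ close to $a_0$, the function $W(\cdot,a)$ has exactly one zero near $\xi_0$.*

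*Proof.* By Lemma 8.3, there is a small box around $(\xi_0,a_0)$ in which $\xi_0$ is the only zero of $W(\cdot,a_0)$, and on whose two sides $\xi=\text{const}$ the function $W$ does not vanish. Put $W_n^\pm=W-\Sigma_n(G_2,a)$, for the two signs of $\xi_1$.

On the zero set of $W_n^\pm$ we have $|W|\asymp\mu^{-n}$. The Łojasiewicz inequality $|\nabla W|\ge c|W|^\theta$, $\theta<1$, shows that $\nabla W$ dominates the gradient $O(n\mu^{-n})$ of the second term. So for large $n$ the zero set is a smooth curve, and every tangency on it is generic.

By Lemma 8.2, none of these tangencies has even order. The curve is therefore locally a graph over $a$, and the number of zeros of $W_n^\pm(\cdot,a)$ does not depend on $a$. But for fixed $a$ and large $n$, each zero of $W(\cdot,a)$ accounts for exactly two zeros of $W_n^+$ and $W_n^-$ together. Hence the number of zeros of $W(\cdot,a)$ is constant. $\square$

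## §9. Density of Positive Metric Entropy

**Lemma 9.1.** *Let $I$ be an open interval disjoint from $\mathcal U$. For $a\in I$, let $D_a$ be either $K_a$ or a continuously varying invariant closed disk with an irrational rotation on its boundary. Then $h(a)=h_{top}(f_a|_{D_a})$ is constant on $I$.*

*Proof.* By Yomdin [Y] and Newhouse [N], entropy is upper semicontinuous in the pair consisting of a $C^\infty$ map and an invariant measure. Thus $h$ is upper semicontinuous, and each $f_a|_{D_a}$ has an ergodic measure of maximal entropy. It suffices to prove that $h\ge h(a_1)$ near each $a_1\in I$, for then every set $\{h\ge c\}$ is open and closed.

We may assume that $h(a_1)>0$. By Katok's theorem ([K]; see [BCS, §2]), $D_{a_1}$ contains homoclinically related horseshoes whose entropies tend to $h(a_1)$. All but finitely many periodic points of a horseshoe are two-sided. Fix a two-sided saddle $p$ in one of them. Let $I'\ni a_1$ be an interval on which $p$ persists in $D_a$, together with one transverse homoclinic point on each branch.

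By Proposition 8.4, each homoclinic point of $p$ continues locally and uniquely in $a$. Distinct points cannot collide, so they keep their order on $W^u(p)$ and on $W^s(p)$. Each therefore stays between two iterates of the chosen transverse points, and continues over all of $I'$.

Let $B$ be a small rectangle around $p$ bounded by arcs of $W^s(p)$ and $W^u(p)$. For every $\epsilon>0$ there is a multiple $n$ of the period such that $f_{a_1}^nB$ crosses $B$ in at least $e^{n(h(a_1)-\epsilon)}$ disjoint strips. The vertices of the finite graph $\partial B\cup f^n\partial B$ are homoclinic points. So this graph moves by an isotopy as $a$ ranges over $I'$, and the crossings persist.

By [KY], the crossings force topological entropy at least $h(a_1)-\epsilon$. The orbits concerned lie in $D_a$, since the manifolds of $p$ cannot meet an invariant boundary curve. As $I'$ does not depend on $\epsilon$, we get $h\ge h(a_1)$ on $I'$. $\square$

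**Theorem 9.2.** *The map $f_a$ has positive metric entropy for an open and dense set of $a\in(-1,3)$. The closure of $\mathcal U$ also contains every parameter near which $h_{top}(f_a|_{K_a})$ is not constant.*

*Proof.* The second assertion is Lemma 9.1 with $D_a=K_a$. For the first, suppose that an open interval $I\subset(-1,3)$ is disjoint from $\mathcal U$.

The elliptic fixed point has trace $2-2\sqrt{1+a}$, so its rotation number has nonzero derivative in $a$. Its first Birkhoff coefficient is nonzero with finitely many exceptions [DMS]. Choose $a_2\in I$ where this coefficient is nonzero and the rotation number $\omega$ is Diophantine.

Apply Moser's theorem [M2] to the Birkhoff normal form. For $a$ close to $a_2$ and on one side of it, we obtain an invariant curve of rotation number $\omega$ around the fixed point. It is a graph in polar coordinates and is determined by $\omega$, so it varies continuously. The disk $D_a$ which it bounds shrinks to the fixed point as $a\to a_2$. By upper semicontinuity, $h(a)\to0$. By Lemma 9.1, $h(a)=0$ for all these $a$.

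Choose such an $a$ for which no periodic point has a root of unity as a multiplier. This excludes only countably many parameters. Indeed, each complex algebraic curve of periodic points projects onto the $a$-line, and all periodic points are saddles when $a$ is large.

On an annulus between two invariant curves in $D_a$, the map is a twist map with zero entropy. By Angenent's theorem [A], it has an essential invariant circle for each rotation number in its rotation interval. Take one with rational rotation number. It is a Lipschitz graph by Birkhoff's theorem, so its periodic points are not elliptic. They are therefore saddles, and they are finite in number. The arcs between them are then common to a stable and an unstable manifold. This contradicts Lemma 8.3. $\square$
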